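\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,margin=3truecm]{geometry}
\usepackage{amssymb,amsfonts}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sy}{\mathcal S}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\title[Coulomb cost and the Lieb--Oxford constant]{Optimal transport with Coulomb cost and the constant in the Lieb--Oxford inequality}
\author{Claude}
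\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound from below the multimarginal optimal transport cost with Coulomb interaction, which is the semiclassical limit of the Hohenberg--Kohn functional. We prove that the Lieb--Oxford inequality holds, for every number of particles and every density, with the constant $\frac{9}{10}(4\pi/3)^{1/3}<1.4508$ found by Lieb and Narnhofer for a uniform background. No gradient correction is needed. Since the optimal constant is at least $1.4442$, this determines it to within half a percent; the previous upper bound was $1.58$. The proof rests on a concavity property of the energy of a screened point charge, and on a sharp inequality between capacity and polarizability which is a three-dimensional counterpart of Suita's conjecture.
\end{abstract}

\maketitle

\section{Introduction and preliminary results}

Apart from the attraction of the nuclei, the energy of $N$ electrons in $\R^3$ is the sum of the kinetic energy and of the Coulomb repulsion,
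\[
 T_\hbar(\psi)=\frac{\hbar^2}{2}\int\abs{\nabla\psi}^2,\qquad
 V_{ee}(\psi)=\int c\,\abs{\psi}^2,\qquad
 c(x_1,\dots,x_N)=\sum_{1\le i<j\le N}\frac1{\abs{x_i-x_j}} .
\]
Here $\psi\in H^1((\R^3\times\Z_2)^N)$ is normalized in $L^2$ and the integrals include the sum over the spins. We denote by $\Sy$ the set of symmetric (bosonic) wave functions and by $\A$ the set of antisymmetric (fermionic) ones.

Density Functional Theory replaces $\psi$ by the law $\rho$ of the position of one particle; we write $\psi\downarrow\rho$. For both statistics $\rho$ ranges over the set $H$ of probability densities with $\sqrt\rho\in H^1(\R^3)$, see \cite{Lieb83}. The many-body problem is then encoded in the Hohenberg--Kohn functionals
\[
 F^\Sy_\hbar(\rho)=\inf_{\psi\in\Sy,\ \psi\downarrow\rho}\{T_\hbar(\psi)+V_{ee}(\psi)\},\qquad
 F^\A_\hbar(\rho)=\inf_{\psi\in\A,\ \psi\downarrow\rho}\{T_\hbar(\psi)+V_{ee}(\psi)\}.
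\]
Both are bounded from below by the optimal transport cost introduced in \cite{BDG,CFK13},
\begin{equation}\label{coulomb}
 C(\rho)=\min_{P\in\Pi(\rho)}\int c\,dP ,
\end{equation}
where $\Pi(\rho)$ is the set of probability measures on $\R^{3N}$ whose $N$ marginals are equal to $\rho$. Extending \cite{CFK13}, Bindini and De Pascale \cite{BD} proved that, as $\hbar\to0$, $F^\Sy_\hbar(\rho)\to C(\rho)$ for every $N$ and $F^\A_\hbar(\rho)\to C(\rho)$ for $N=2,3$. The fermionic limit for every $N$ was obtained in \cite{CFK18}, and for mixed states in \cite{Lewin}. Thus $C(\rho)$ is the best possible lower bound for the repulsion of $N$ electrons with density $\rho$.

This paper concerns the comparison of $C(\rho)$ with explicit functionals of the density. Let
\[
 n=N\rho,\qquad D(n)=\frac12\iint\frac{n(x)n(y)}{\abs{x-y}}\,dx\,dy
\]
be the charge density and its Hartree energy, and set
\[
 \Lambda_N=\sup_\rho\frac{D(n)-C(\rho)}{\int n^{4/3}},\qquad \Lambda=\sup_{N\ge1}\Lambda_N ,
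\]
the first supremum being over the probability densities $\rho\in L^{4/3}(\R^3)$. The Lieb--Oxford inequality \cite{Lieb79,LO} states that $\Lambda$ is finite. It is one of the few exact constraints on the exchange-correlation energy, and a bound for $\Lambda$ is built into widely used approximate functionals such as that of \cite{PBE}.

If $n$ is the characteristic function of a ball of volume $N$, then $(C(\rho)-D(n))/N$ converges, as $N\to\infty$, to the energy $e_{\rm UEG}$ of the classical uniform electron gas \cite{LLS18}. By \cite{CP,LLS19} this number is the ground state energy per particle of jellium at unit density, and so it does not exceed the energy $-1.4442\ldots$ of the body-centred cubic crystal. Hence
\begin{equation}\label{lower}
 \Lambda\ \ge\ -e_{\rm UEG}\ \ge\ 1.4442 .
\end{equation}
It has been conjectured that the uniform gas is extremal, and that $\Lambda$ is about $1.44$; see \cite{LP,OC,RPCP} and the discussion in \cite{SVG,LLS22}. Put
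\[
 K=\frac9{10}\Bigl(\frac{4\pi}3\Bigr)^{1/3}=1.45079\ldots
\]
Our main result is the following.

\begin{thm}\label{main}
For every $N\ge1$ and every probability density $\rho\in L^{4/3}(\R^3)$,
\[
 C(\rho)\ \ge\ D(n)-K\int_{\R^3}n^{4/3}.
\]
In particular the same lower bound holds for $V_{ee}(\psi)$ whenever $\psi\downarrow\rho$, and
\[
 1.4442\le\Lambda\le1.4508 .
\]
\end{thm}

It is the case $\eta=n$ of a stronger inequality, in which the local term is evaluated on an arbitrary comparison density.

\begin{thm}\label{strong}
For every $N\ge1$, every probability density $\rho\in L^{6/5}(\R^3)$ and every nonnegative $\eta\in L^{6/5}(\R^3)\cap L^{4/3}(\R^3)$,
\begin{equation}\label{eq-strong}
 C(\rho)\ \ge\ D(n)-4D(n-\eta)-K\int_{\R^3}\eta^{4/3}.
\end{equation}
\end{thm}

The freedom in the choice of $\eta$ gives bounds which depend on the number of particles.

\begin{cor}\label{finiteN}
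For every $N\ge1$,
\[
 \Lambda_N\le\min_{0\le\delta\le1}\bigl\{K(1-\delta)^{4/3}+4\Lambda_1N^{2/3}\delta^2\bigr\}.
\]
With the value $\Lambda_1\approx1.092$ computed in \cite{LO}, this gives $\Lambda_N\le K-0.11\,N^{-2/3}$ and $\Lambda_2\le1.33$.
\end{cor}

The first upper bound for $\Lambda$ was $8.52$, due to Lieb \cite{Lieb79}. It was lowered to $1.68$ by Lieb and Oxford \cite{LO}, to $1.64$ by Chan and Handy \cite{CH}, and to $1.58$ by Lewin, Lieb and Seiringer \cite{LLS22}; the last is the best bound known to us. The constant $K$ goes back to Lieb and Narnhofer \cite{LN}, who obtained it for point charges in a \emph{uniform} background. Benguria, Bley and Loss \cite{BBL} and Lewin and Lieb \cite{LL} approached it for general densities, but with additional gradient terms whose coefficients blow up as the constant tends to $K$. Theorem \ref{main} shows that these terms can be dropped. For two particles it is known that $\Lambda_2\ge1.234$, see \cite{LO}. Optimizers at fixed $N$ have recently been studied in \cite{DL,Ros}.

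Like the previous proofs, ours starts from Onsager's idea \cite{Ons} of replacing each point charge by a cloud. In \cite{LO,CH,BBL,LL,LLS22} the cloud is radial, and its size is chosen from the value of the density at the centre. We take instead the portion of the density which screens the point charge. This cloud solves an obstacle problem and its shape adapts to the density. It is a familiar object: it is the partial balayage of a point mass \cite{GS}, it is close to the cell of the heuristic point-charge-plus-continuum model \cite{SPK}, and the lower bound it produces is a form of Teller's no-binding theorem \cite{Teller,LS}.

The difficulty is to estimate the energy $e(t,x)$ gained by screening a charge $t$ placed at $x$, which depends on the density in a nonlinear and nonlocal way. We do not estimate it pointwise. We show that the second derivatives of $e$ in $(t,x)$ are the capacity and the polarizability of a conductor, and we prove a sharp inequality between these two quantities (Theorem \ref{polar}). After integration in $x$ this inequality becomes a concavity property in $t$, which gives the constant $K$ (Theorem \ref{energy}). These two theorems are the new part of the argument. The proofs use no numerical computation.

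\begin{rmk}
We do not prove the conjectured identity $\Lambda=-e_{\rm UEG}$. We obtain it up to a factor: $\abs{e_{\rm UEG}}\le\Lambda\le1.0046\abs{e_{\rm UEG}}$. By \eqref{lower}, any constant smaller than $K$ in Theorem \ref{main} would also improve the bound of \cite{LN} for jellium.
\end{rmk}

\section{Tools: Coulomb energy and induced charges}

\subsection{Coulomb energy and Onsager's lemma}

We denote by $C_0$ the space of continuous functions on $\R^3$ which vanish at infinity, and by $\dot H^1$ the space of functions in $L^6(\R^3)$ with gradient in $L^2(\R^3)$. All functions are real. For $f\in L^{6/5}(\R^3)$ the potential $U^f=f*\abs{\,\cdot\,}^{-1}$ belongs to $\dot H^1$ and solves $-\Delta U^f=4\pi f$. The bilinear form
\[
 D(f,h)=\frac12\int f\,U^h=\frac1{8\pi}\int\nabla U^f\cdot\nabla U^h
\]
is symmetric, nonnegative and continuous on $L^{6/5}(\R^3)$, and $D(f)=D(f,f)$. If $f$ is bounded with compact support, then $U^f\in C_0\cap C^1(\R^3)$.

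Onsager's lemma does not need radial clouds. We use it in the following form.

\begin{lmm}\label{onsager}
Let $x_1,\dots,x_N\in\R^3$, and let $\nu_1,\dots,\nu_N$ be nonnegative bounded functions with compact support such that $U^{\nu_i}(y)\le\abs{y-x_i}^{-1}$ for all $y$. Then, for every $\eta\in L^{6/5}(\R^3)$,
\[
 c(x_1,\dots,x_N)\ge\sum_{i=1}^N\bigl(2D(\nu_i,\eta)-D(\nu_i)\bigr)-D(\eta).
\]
\end{lmm}

\begin{proof}
For $i\ne j$,
\[
 2D(\nu_i,\nu_j)=\int\nu_j\,U^{\nu_i}\le\int\frac{\nu_j(y)}{\abs{y-x_i}}\,dy=U^{\nu_j}(x_i)\le\frac1{\abs{x_i-x_j}} .
\]
Hence $c(x_1,\dots,x_N)\ge D(\sum_i\nu_i)-\sum_iD(\nu_i)$. It remains to expand the inequality $D(\sum_i\nu_i-\eta)\ge0$.
\end{proof}

\subsection{Induced charges and inversion}

Let $q\in C_c^\infty(\R^3)$ be nonnegative. We think of $q$ as a soft grounded conductor: a perfect conductor would correspond to $q=+\infty$ on a body and $q=0$ outside.

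\begin{lmm}\label{fredholm}
The operator $\varphi\mapsto\varphi+U^{q\varphi}$ is an isomorphism of $C_0$.
\end{lmm}

\begin{proof}
The operator $\varphi\mapsto U^{q\varphi}$ is compact by the Arzel\`a--Ascoli theorem, so it is enough to prove injectivity. If $\varphi=-U^{q\varphi}$, then $\int q\varphi^2=-2D(q\varphi)\le0$. Thus $q\varphi=0$, and so $\varphi=0$.
\end{proof}

\begin{defi}
Let $f$ be smooth in a neighbourhood of $\supp q$. By Lemma \ref{fredholm} there is a unique pair $(\sigma_f,\varphi_f)$, with $\varphi_f\in C_0$, such that
\begin{equation}\label{induced}
 \sigma_f=q\,(f-\varphi_f),\qquad \varphi_f=U^{\sigma_f}.
\end{equation}
We call $\sigma_f$ the \emph{charge induced} by $f$, and we define the \emph{response form}
\[
 R_q(f,h)=\int\sigma_f\,h .
\]
\end{defi}

By elliptic regularity $\varphi_f$ is smooth. Writing $h=(h-\varphi_h)+\varphi_h$ we find
\begin{equation}\label{response}
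 R_q(f,h)=\int q\,(f-\varphi_f)(h-\varphi_h)+\frac1{4\pi}\int\nabla\varphi_f\cdot\nabla\varphi_h ,
\end{equation}
so that $R_q$ is symmetric and nonnegative. It is also invariant under the Kelvin transform.

\begin{lmm}\label{kelvin}
Suppose that $0\notin\supp q$, and set
\[
 z^*=\frac z{\abs z^2},\qquad q^*(z)=\abs z^{-4}q(z^*),\qquad f^*(z)=\abs z^{-1}f(z^*).
\]
Then $q^*\in C_c^\infty(\R^3\setminus\{0\})$ and $R_{q^*}(f^*,h^*)=R_q(f,h)$.
\end{lmm}

\begin{proof}
Let $\tilde\sigma(z)=\abs z^{-5}\sigma_f(z^*)$. The inversion has Jacobian $\abs w^{-6}$ at $w$ and satisfies $\abs{z^*-w^*}=\abs{z-w}/(\abs z\abs w)$. Therefore, for $z\neq0$,
\[
 \varphi_f(z^*)=\int\frac{\abs z\abs w}{\abs{z-w}}\,\sigma_f(w^*)\,\abs w^{-6}\,dw=\abs z\,U^{\tilde\sigma}(z).
\]
By \eqref{induced} we get $\tilde\sigma=q^*(f^*-U^{\tilde\sigma})$, which means that $\tilde\sigma$ is the charge induced by $f^*$ on $q^*$. Finally
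\[
 \int\tilde\sigma\,h^*=\int\sigma_f(z^*)\,h(z^*)\abs z^{-6}\,dz=\int\sigma_f\,h .\qedhere
\]
\end{proof}

\section{A concavity result and proofs of the main theorems}

We fix a nonnegative background $\eta\in C_c^\infty(\R^3)$, a number $\eps>0$, and a nondecreasing function $\theta\in C^\infty(\R)$ with
\[
 \theta=0\ \text{ on }(-\infty,\eps],\qquad\theta=1\ \text{ on }[2\eps,+\infty).
\]
Its primitive $\Theta(r)=\int_0^r\theta$ is convex, nonnegative and $1$-Lipschitz, and it satisfies $\Theta(r)\ge r-2\eps$. For $t>0$ and $x\in\R^3$ let $G_{t,x}(y)=t/\abs{y-x}$ be the potential of a charge $t$ placed at $x$.

\begin{defi}
The \emph{screening energy} of the charge $t$ at the point $x$ is
\begin{equation}\label{def-e}
 e(t,x)=\min_{\varphi\in\dot H^1}\Bigl\{\frac1{8\pi}\int\abs{\nabla\varphi}^2+\int\eta\,\Theta(G_{t,x}-\varphi)\Bigr\}.
\end{equation}
\end{defi}

The parameter $\eps$ only serves to avoid free boundaries. For $\eps=0$ and a constant background, the screening cloud is the part of $\eta$ in the ball of charge $t$ centred at $x$, and $e(t,x)=Kt^{5/3}\eta^{1/3}$; this is the computation of \cite{LN}. We will prove that, on average, no background gives more.

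\begin{thm}\label{energy}
The function $e$ is smooth on $(0,+\infty)\times\R^3$ and has compact support in $x$ for each $t$. Moreover
\begin{equation}\label{eq-energy}
 \int\eta(x)\,e(t,x)\,dx+\frac1{24\pi t}\int\abs{\nabla_xe(t,x)}^2dx\le K\,t^{5/3}\int\eta^{4/3}.
\end{equation}
\end{thm}

The geometric fact behind this estimate is the following one, in which $z_1,z_2,z_3$ are the coordinate functions.

\begin{thm}\label{polar}
For every nonnegative $q\in C_c^\infty(\R^3)$,
\begin{equation}\label{eq-polar}
 R_q(1,1)\sum_{k=1}^3R_q(z_k,z_k)-\sum_{k=1}^3R_q(1,z_k)^2\ \ge\ 3\,R_q(1,1)^4 .
\end{equation}
\end{thm}

The number $R_q(1,1)$ is the capacity of $q$, and the left-hand side of \eqref{eq-polar} is the capacity times the trace of the polarizability tensor (for these notions see \cite{SS}). So the mean polarizability is at least the cube of the capacity. For a perfectly conducting ball the two are equal.

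The planar analogue, for perfect conductors, is Suita's conjecture \cite{Suita}. It was proved by B{\l}ocki \cite{Blocki}; see also \cite{GZ}. From these works we borrow the idea of integrating by parts with weights which are functions of the Green function and solve a system of ordinary differential equations. The role of complex analysis is played here by a null Lagrangian. We do not know of a reference for the three-dimensional inequality; for related properties of the Robin function see \cite{BF}.

We prove Theorem \ref{polar} in Subsection \ref{s-polar} and Theorem \ref{energy} in Subsections \ref{s-cloud}--\ref{s-conc}. The last two subsections return to the transport problem.

\subsection{Capacity and polarizability}\label{s-polar}

For a $3\times3$ matrix $M$, with Hilbert--Schmidt norm $\abs M$, define
\[
 J(M)=(\tr M)^2-\tr(M^2),\qquad L(M)=\abs M^2-\tfrac12J(M).
\]
Since $\abs{I-M}^2=3-2\tr M+\abs M^2$ and $J(I-M)=6-4\tr M+J(M)$, we have
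\begin{equation}\label{L-inv}
 L(I-M)=L(M).
\end{equation}
If $\Phi$ is a smooth vector field and $(\nabla\Phi)_{ij}=\partial_j\Phi_i$, then
\begin{equation}\label{null}
 J(\nabla\Phi)=\dive Y_\Phi,\qquad\text{where}\quad Y_\Phi=(\dive\Phi)\,\Phi-(\nabla\Phi)\,\Phi .
\end{equation}
For $0<u<1$ we put $s=1+u+u^2$ and introduce the weights
\begin{equation}\label{weights}
 a(u)=\frac{9u^2}{(1-u)\,s^2},\qquad b(u)=\frac{3u^3(2+u)}{2s^2}.
\end{equation}

\begin{lmm}\label{algebra}
For $0<u<1$ we have $(1-u)a\le1$. Moreover, for every matrix $M$ and all $p,\xi\in\R^3$, the quantity
\[
 Q=L(M)+b\,J(M)+2a\,p\cdot M\xi+b'\bigl((p\cdot\xi)\tr M-\xi\cdot Mp\bigr)+a'\abs p^2\abs\xi^2
\]
is nonnegative.
\end{lmm}

\begin{proof}
The first claim follows from $(1-u)a=(3u/s)^2$ and $s-3u=(1-u)^2$.

For the second we begin with an identity. From $s^2=1+2u+3u^2+2u^3+u^4$ we get
\[
 \frac32-b=\frac{3(1+2u+3u^2)}{2s^2}>0,\qquad b'=\frac{9u^2(1+u)}{s^3}=a\,\frac{1-u^2}{s}.
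\]
Set
\[
 \alpha=2a-b'=a\,\frac{1+2u+3u^2}{s},\qquad\beta=a+b'=a\,\frac{2+u}{s},
\]
and
\[
 I_1=\frac{\alpha^2}{\frac32-b}=\frac23a^2(1+2u+3u^2),\qquad I_2=\frac{\beta^2}{b}=\frac23a^2\,\frac{2+u}{u^3}.
\]
Logarithmic differentiation gives
\[
 \frac{a'}{a}=\frac2u+\frac1{1-u}-\frac{2(1+2u)}s=\frac{2-u-u^2+3u^3}{u(1-u)s}.
\]
We substitute $1/(1-u)=as^2/(9u^2)$ and use $s\,(2-u-u^2+3u^3)=2+u+u^3+2u^4+3u^5$. This yields
\begin{equation}\label{ode}
 6a'=\frac23a^2\,\frac{2+u+u^3+2u^4+3u^5}{u^3}=I_1+I_2 .
\end{equation}

Now write $M=S+A+\frac\tau3I$, with $S$ symmetric and traceless, $A$ antisymmetric and $\tau=\tr M$. Then
\[
 \abs M^2=\abs S^2+\abs A^2+\tfrac13\tau^2,\qquad J(M)=-\abs S^2+\abs A^2+\tfrac23\tau^2 .
\]
With $\gamma=2a+b'$, $X=\abs p^2\abs\xi^2$ and $W=(p\cdot\xi)^2\le X$, we obtain
\begin{align*}
 Q={}&\Bigl[\bigl(\tfrac32-b\bigr)\abs S^2+\alpha\,p\cdot S\xi\Bigr]
 +\Bigl[\bigl(\tfrac12+b\bigr)\abs A^2+\gamma\,p\cdot A\xi\Bigr]\\
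 &+\tfrac23\Bigl[b\,\tau^2+\beta\,\tau\,(p\cdot\xi)\Bigr]+a'X .
\end{align*}
The traceless symmetric part of $p\otimes\xi$ has squared norm $\frac X2+\frac W6$, and its antisymmetric part has squared norm $\frac{X-W}2$. Minimizing the three brackets in $S$, $A$ and $\tau$, we find
\begin{equation}\label{Qmin}
 Q\ge a'X-\frac{I_1}4\Bigl(\frac X2+\frac W6\Bigr)-\frac{\gamma^2}{\frac12+b}\cdot\frac{X-W}8-\frac{I_2}6\,W .
\end{equation}
Since $3\gamma=\alpha+4\beta$ and $3(\frac12+b)=(\frac32-b)+4b$, the Cauchy--Schwarz inequality gives
\[
 \frac{\gamma^2}{\frac12+b}=\frac13\cdot\frac{(\alpha+4\beta)^2}{(\frac32-b)+4b}\le\frac{I_1+4I_2}3 .
\]
When this is inserted in \eqref{Qmin}, the terms containing $W$ cancel. We are left with $Q\ge\bigl(a'-\frac16(I_1+I_2)\bigr)X$, and the right-hand side is zero by \eqref{ode}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polar}]
Let $\kappa=R_q(1,1)$. If $\kappa=0$, then $R_q(1,z_k)=0$ by the Cauchy--Schwarz inequality and both sides of \eqref{eq-polar} vanish. Suppose $\kappa>0$ and let $\bar z_k=R_q(1,z_k)/\kappa$. The left-hand side of \eqref{eq-polar} equals $\kappa\sum_kR_q(z_k-\bar z_k,z_k-\bar z_k)$. After a translation of $q$ we may therefore assume that $R_q(1,z_k)=0$ for $k=1,2,3$, and we have to show that
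\begin{equation}\label{goal}
 \sum_{k=1}^3R_q(z_k,z_k)\ge3\kappa^3 .
\end{equation}

Let $u$ be the potential $\varphi_f$ in \eqref{induced} for $f=1$, so that $-\Delta u=4\pi q(1-u)$. The function $1-u$ solves $(-\Delta+4\pi q)(1-u)=0$ and tends to $1$ at infinity. By the strong maximum principle it is positive. Hence $u=U^{q(1-u)}$ is positive too, and $0<u<1$ on $\R^3$. As the total induced charge is $\kappa$, for $\abs z\to\infty$ we have
\begin{equation}\label{asy-u}
 u=\frac\kappa{\abs z}+O(\abs z^{-2}),\qquad\nabla u=-\frac{\kappa z}{\abs z^3}+O(\abs z^{-3}).
\end{equation}

Next consider the vector fields $v=(\varphi_{z_1},\varphi_{z_2},\varphi_{z_3})$ and $\Phi(z)=z-v(z)$. The charge induced by $z_k$ has integral $R_q(z_k,1)=0$. Thus
\begin{equation}\label{asy-v}
 v=O(\abs z^{-2}),\qquad\nabla v=O(\abs z^{-3}).
\end{equation}
By \eqref{null} and \eqref{asy-v} we have $\int J(\nabla v)=0$. Using \eqref{response} and \eqref{L-inv} we deduce that
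\begin{equation}\label{trace}
 4\pi\sum_{k=1}^3R_q(z_k,z_k)=\int\bigl(\abs{\nabla v}^2+4\pi q\abs\Phi^2\bigr)=\int\bigl(L(\nabla\Phi)+4\pi q\abs\Phi^2\bigr).
\end{equation}

We compare the last integrand with the divergence of the smooth vector field
\[
 Z=-a(u)\abs\Phi^2\nabla u-b(u)\,Y_\Phi .
\]
Write $M=\nabla\Phi$, $p=\Phi$ and $\xi=\nabla u$. By \eqref{null} and the equation for $u$,
\begin{align*}
 \dive Z={}&-a'\abs p^2\abs\xi^2-2a\,p\cdot M\xi+4\pi q\,(1-u)\,a\abs p^2\\
 &-b\,J(M)-b'\bigl((p\cdot\xi)\tr M-\xi\cdot Mp\bigr).
\end{align*}
Lemma \ref{algebra} then gives
\begin{equation}\label{calibration}
 L(\nabla\Phi)+4\pi q\abs\Phi^2-\dive Z=Q+4\pi q\abs\Phi^2\bigl(1-(1-u)a\bigr)\ge0 .
\end{equation}

It remains to compute the flux of $Z$ at infinity. As $u\to0$ we have $a=9u^2+O(u^3)$ and $b=3u^3+O(u^4)$, while \eqref{asy-v} gives $Y_\Phi=2z+O(\abs z^{-2})$. Together with \eqref{asy-u} this shows that
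\[
 Z=(9\kappa^3-6\kappa^3)\frac z{\abs z^3}+O(\abs z^{-3}).
\]
So the flux through the sphere of radius $r$ tends to $12\pi\kappa^3$ as $r\to\infty$. Integrating \eqref{calibration} over $B(0,r)$ and using \eqref{trace}, we obtain \eqref{goal}.
\end{proof}

\begin{rmk}
The weights \eqref{weights} are found by requiring that $Q$ vanish for the perfectly conducting unit ball, for which $u=1/\abs z$ and $\Phi=(1-\abs z^{-3})z$ in $\{\abs z>1\}$.
\end{rmk}

We will apply Theorem \ref{polar} after an inversion. Given $x\in\R^3$, let
\begin{equation}\label{multipoles}
 f_0(y)=\frac1{\abs{y-x}},\qquad f_k(y)=\frac{\partial}{\partial x_k}\frac1{\abs{y-x}}=\frac{y_k-x_k}{\abs{y-x}^3}\quad(k=1,2,3).
\end{equation}

\begin{cor}\label{robin}
If $q\in C_c^\infty(\R^3)$ is nonnegative and $x\notin\supp q$, then
\[
 R_q(f_0,f_0)\sum_{k=1}^3R_q(f_k,f_k)\ge3R_q(f_0,f_0)^4+\sum_{k=1}^3R_q(f_0,f_k)^2 .
\]
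\end{cor}

\begin{proof}
We may take $x=0$. Then $f_0^*=1$ and $f_k^*=z_k$, so the claim follows from Lemma \ref{kelvin} and from Theorem \ref{polar} applied to $q^*$.
\end{proof}

\subsection{The screening cloud}\label{s-cloud}

Let $m=2\eps+\norm{U^\eta}_\infty$. At the point $y=x$, where $G_{t,x}=+\infty$, we use the conventions $\theta(+\infty)=1$ and $\theta'(+\infty)=0$.

\begin{lmm}\label{cloud}
Problem \eqref{def-e} has a unique minimizer $\varphi_{t,x}$, which is the only solution in $C_0$ of
\begin{equation}\label{EL}
 \varphi=U^\nu,\qquad\nu=\eta\,\theta(G_{t,x}-\varphi).
\end{equation}
Denote by $\nu_{t,x}$ the corresponding charge, and let $q_{t,x}=\eta\,\theta'(G_{t,x}-\varphi_{t,x})$. Then:
\begin{itemize}
\item[(i)] $0\le\nu_{t,x}\le\eta$, with $\nu_{t,x}=\eta$ in $B(x,t/m)$ and $\nu_{t,x}=0$ outside $B(x,t/\eps)$;
\item[(ii)] $q_{t,x}$ is nonnegative, belongs to $C_c^\infty(\R^3)$ and vanishes in $B(x,t/m)$;
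\item[(iii)] $0\le\varphi_{t,x}\le G_{t,x}$.
\end{itemize}
\end{lmm}

\begin{proof}
The functional in \eqref{def-e} is continuous, coercive and strictly convex on $\dot H^1$. It thus has a unique critical point, which is its minimizer, and \eqref{EL} is the Euler--Lagrange equation. Every solution of \eqref{EL} is the potential of a function $\nu$ with $0\le\nu\le\eta$. Hence it belongs to $\dot H^1\cap C_0$ and satisfies $0\le\varphi\le U^\eta$.

These bounds give $G_{t,x}-\varphi>2\eps$ in $B(x,t/m)$ and $G_{t,x}-\varphi\le\eps$ outside $B(x,t/\eps)$, which proves (i). In the equation $-\Delta\varphi=4\pi\nu$ the right-hand side is $4\pi\eta$ near $x$, and is a smooth function of $(y,\varphi)$ elsewhere. So $\varphi$ is smooth by elliptic regularity, and (ii) follows.

Finally, the set $\{G_{t,x}<\varphi\}$ is open and stays away from $x$, and $\nu=0$ on it. On this set $G_{t,x}-\varphi$ is harmonic, and it vanishes on the boundary and at infinity. By the maximum principle the set is empty, which proves (iii).
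\end{proof}

\subsection{Derivatives of the screening energy}

We consider the gradient of the potential of the cloud, evaluated at the point charge:
\[
 E(t,x)=(\nabla\varphi_{t,x})(x).
\]
Whenever $\nabla$ and $\dive$ are applied to functions of $(t,x)$, they act on the variable $x$.

\begin{lmm}\label{derivatives}
The functions $e$ and $E$ are smooth on $(0,+\infty)\times\R^3$, and they vanish when the distance from $x$ to $\supp\eta$ exceeds $t/\eps$. With $q=q_{t,x}$ and the notation \eqref{multipoles}, we have
\begin{gather}
 \nabla e=tE,\qquad\partial_t^2e=R_q(f_0,f_0),\qquad\partial_tE_k=R_q(f_0,f_k),\label{der1}\\
 \dive E=-4\pi\eta(x)+t\sum_{k=1}^3R_q(f_k,f_k).\label{der2}
\end{gather}
\end{lmm}

\begin{proof}
If $x$ is farther than $t/\eps$ from $\supp\eta$, then $\varphi=0$ solves \eqref{EL} and the minimum in \eqref{def-e} is zero. The rest of the proof is in three steps.

\smallskip
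\emph{Step 1: smooth dependence of the cloud.} Let $\chi\in C^\infty(\R)$ be nondecreasing, equal to the identity on $(-\infty,m+1]$ and constant on $[m+2,+\infty)$. The function $\chi(G_{t,x}(y))$ is smooth in $(t,x,y)$. If $\norm\varphi_\infty<\norm{U^\eta}_\infty+1$, we may replace $G_{t,x}$ by $\chi(G_{t,x})$ without changing $\theta(G_{t,x}-\varphi)$. Hence, on this ball of $C_0$, the map
\[
 (t,x,\varphi)\longmapsto\varphi-U^{\eta\,\theta(G_{t,x}-\varphi)}\in C_0
\]
is smooth. Its differential with respect to $\varphi$ at $\varphi_{t,x}$ is the isomorphism of Lemma \ref{fredholm}, with $q=q_{t,x}$. By the implicit function theorem and the uniqueness in Lemma \ref{cloud}, $\varphi_{t,x}$ and $\nu_{t,x}$ are smooth functions of $(t,x)$ with values in $C_0$. Differentiating \eqref{EL}, we find
\[
 \partial_t\nu=q\,(f_0-U^{\partial_t\nu}),\qquad\partial_{x_k}\nu=q\,(tf_k-U^{\partial_{x_k}\nu}).
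\]
In the notation \eqref{induced} this says that
\begin{equation}\label{der-nu}
 \partial_t\nu_{t,x}=\sigma_{f_0},\qquad\partial_{x_k}\nu_{t,x}=t\,\sigma_{f_k}.
\end{equation}
By Lemma \ref{cloud}(i), for $(t,x)$ close to a given $(t_0,x_0)$ the function $\eta-\nu_{t,x}$ vanishes in a fixed ball around $x_0$. Therefore
\[
 \varphi_{t,x}(y)=U^\eta(y)-U^{\eta-\nu_{t,x}}(y)
\]
is jointly smooth in $(t,x,y)$ near $(t_0,x_0,x_0)$. In particular $\varphi_{t,x}(x)$ and $E(t,x)$ are smooth functions of $(t,x)$.

\smallskip
\emph{Step 2: first derivatives of $e$.} Let $G,\varphi,\nu$ correspond to $(t,x)$, and let $\hat G,\hat\varphi,\hat\nu$ correspond to $(\hat t,\hat x)$. By convexity,
\[
 e(\hat t,\hat x)-e(t,x)\ge\frac1{4\pi}\int\nabla\varphi\cdot\nabla(\hat\varphi-\varphi)+\int\nu\,(\hat G-G-\hat\varphi+\varphi)=\int\nu\,(\hat G-G),
\]
where the equality comes from \eqref{EL}. The last integral is $\hat t\,\varphi(\hat x)-t\,\varphi(x)$. Exchanging the two points, we obtain
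\[
 \hat t\,\varphi(\hat x)-t\,\varphi(x)\le e(\hat t,\hat x)-e(t,x)\le\hat t\,\hat\varphi(\hat x)-t\,\hat\varphi(x).
\]
By Step 1 both bounds are equal to
\[
 (\hat t-t)\,\varphi(x)+t\,\nabla\varphi(x)\cdot(\hat x-x)+O\bigl(\abs{\hat t-t}^2+\abs{\hat x-x}^2\bigr).
\]
So $e$ is differentiable, with $\partial_te=\varphi_{t,x}(x)$ and $\nabla e=tE$. It follows that $e$ is smooth.

\smallskip
\emph{Step 3: second derivatives.} If $\sigma$ is supported in $\supp q$, then $U^\sigma(x)=\int\sigma f_0$ and $\partial_kU^\sigma(x)=\int\sigma f_k$. Hence \eqref{der-nu} gives
\[
 \partial_t^2e=\int\sigma_{f_0}f_0,\qquad\partial_tE_k=\int\sigma_{f_0}f_k,\qquad
 \partial_{x_k}E_k=(\partial_k^2\varphi_{t,x})(x)+t\int\sigma_{f_k}f_k .
\]
The first two formulas complete the proof of \eqref{der1}. Summing the third over $k$ and using $\Delta\varphi_{t,x}(x)=-4\pi\eta(x)$, we get \eqref{der2}.
\end{proof}

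\subsection{Concavity with respect to the charge}\label{s-conc}

Define
\[
 j(t)=t\int\abs{E(t,x)}^2dx=\frac1t\int\abs{\nabla e(t,x)}^2dx,
\]
and let
\[
 \Psi(t)=\int\eta(x)\,e(t,x)\,dx+\frac{j(t)}{24\pi}-K\,t^{5/3}\int\eta^{4/3}
\]
be the difference between the two sides of \eqref{eq-energy}. By Lemma \ref{derivatives} these functions are smooth for $t>0$, and we may differentiate under the integral sign.

\begin{prop}\label{concave}
The function $\Psi$ is concave on $(0,+\infty)$.
\end{prop}

\begin{proof}
Set $g=\partial_t^2e\ge0$. We apply Corollary \ref{robin} to $q_{t,x}$, as Lemma \ref{cloud}(ii) allows, and multiply by $t$. By \eqref{der1} and \eqref{der2} the result is the pointwise inequality
\begin{equation}\label{pointwise}
 g\,(4\pi\eta+\dive E)\ge3t\,g^4+t\abs{\partial_tE}^2 .
\end{equation}
Differentiating the identity $\nabla e=tE$ twice in $t$ gives $\nabla g=2\,\partial_tE+t\,\partial_t^2E$. We integrate \eqref{pointwise} in $x$, and then integrate by parts the term $g\dive E$:
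\[
 4\pi\int\eta g\ge3t\int g^4+\int\Bigl(t\abs{\partial_tE}^2+2E\cdot\partial_tE+t\,E\cdot\partial_t^2E\Bigr).
\]
The last integrand is exactly $\frac12\partial_t^2\bigl(t\abs E^2\bigr)$. Hence
\begin{equation}\label{integrated}
 \int\eta g\ge\frac{3t}{4\pi}\int g^4+\frac{j''(t)}{8\pi}.
\end{equation}
On the other hand, Young's inequality with exponents $4$ and $4/3$ gives
\[
 \frac{3t}{4\pi}\,g^4\ge4\eta g-3\Bigl(\frac{4\pi}{3t}\Bigr)^{1/3}\eta^{4/3}.
\]
Inserting this in \eqref{integrated} and dividing by $3$, we obtain
\[
 \int\eta g+\frac{j''(t)}{24\pi}\le\Bigl(\frac{4\pi}{3t}\Bigr)^{1/3}\int\eta^{4/3}.
\]
Since $(Kt^{5/3})''=\frac{10}9Kt^{-1/3}=(4\pi/(3t))^{1/3}$, this is the inequality $\Psi''(t)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
The regularity of $e$ and the statement on its support are in Lemma \ref{derivatives}. Let us examine $\Psi$ as $t\to0$, with $\eps$ fixed. Taking $\varphi=0$ in \eqref{def-e} we get
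\[
 0\le e(t,x)\le\norm\eta_\infty\int_{B(x,t/\eps)}\frac t{\abs{y-x}}\,dy=\frac{2\pi\norm\eta_\infty}{\eps^2}\,t^3 .
\]
By Lemma \ref{cloud}(i),
\[
 \abs{E(t,x)}\le\norm\eta_\infty\int_{B(x,t/\eps)}\frac{dy}{\abs{y-x}^2}=\frac{4\pi\norm\eta_\infty}\eps\,t .
\]
For $t\le1$ the support of $E(t,\cdot)$ lies in a fixed ball, so $j(t)=O(t^3)$. Thus $\Psi(t)/t\to0$ as $t\to0$. Since $\Psi$ is concave and $\Psi(0^+)=0$, the ratio $\Psi(t)/t$ is nonincreasing. Therefore $\Psi\le0$, which is \eqref{eq-energy}.
\end{proof}

\subsection{An admissible potential for the dual problem}

From now on the charge is $t=1$, and we write $e(x)$ for $e(1,x)$. The next statement says that $U^\eta-e$ is, up to an additive constant, admissible in the Kantorovich dual of \eqref{coulomb}.

\begin{prop}\label{dual}
For all $x_1,\dots,x_N\in\R^3$,
\[
 c(x_1,\dots,x_N)\ge\sum_{i=1}^N\bigl(U^\eta(x_i)-e(x_i)\bigr)-D(\eta)-2\eps N\int\eta .
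\]
\end{prop}

\begin{proof}
Let $\nu_i=\nu_{1,x_i}$, $\varphi_i=U^{\nu_i}$ and $w_i=G_{1,x_i}-\varphi_i$. By Lemma \ref{cloud}(iii) the clouds $\nu_i$ satisfy the hypothesis of Lemma \ref{onsager}. Moreover
\[
 2D(\nu_i,\eta)-D(\nu_i)=U^\eta(x_i)-\int\eta\,w_i-\frac1{8\pi}\int\abs{\nabla\varphi_i}^2 .
\]
Since $w_i\le\Theta(w_i)+2\eps$ and $\varphi_i$ is the minimizer in \eqref{def-e}, the right-hand side is at least $U^\eta(x_i)-e(x_i)-2\eps\int\eta$. The claim follows from Lemma \ref{onsager}.
\end{proof}

\subsection{Conclusions}

We can now prove the results stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{strong}]
The right-hand side of \eqref{eq-strong} is continuous with respect to $\eta$ in $L^{6/5}\cap L^{4/3}$, so we may assume that $\eta\in C_c^\infty(\R^3)$. We integrate the inequality of Proposition \ref{dual} against any $P\in\Pi(\rho)$. Since $\int nU^\eta-D(\eta)=D(n)-D(n-\eta)$, we obtain
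\begin{equation}\label{almost}
 C(\rho)\ge D(n)-D(n-\eta)-\int n\,e-2\eps N\int\eta .
\end{equation}
As $e\in C_c^\infty(\R^3)$, the elementary inequality $\xi\cdot\zeta\le\frac32\abs\xi^2+\frac16\abs\zeta^2$ gives
\[
 \int(n-\eta)\,e=\frac1{4\pi}\int\nabla U^{n-\eta}\cdot\nabla e\le3D(n-\eta)+\frac1{24\pi}\int\abs{\nabla e}^2 .
\]
Adding $\int\eta e$ to both sides and using Theorem \ref{energy} with $t=1$, we find
\[
 \int n\,e\le3D(n-\eta)+K\int\eta^{4/3}.
\]
The right-hand side does not depend on $\eps$. We insert this bound in \eqref{almost} and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\rho\in L^1\cap L^{4/3}\subset L^{6/5}$, we may apply Theorem \ref{strong} with $\eta=n$. This proves the inequality, and so $\Lambda\le K<1.4508$. The lower bound for $\Lambda$ is \eqref{lower}. Finally, if $\psi\downarrow\rho$, then the sum of $\abs\psi^2$ over the spins is an element of $\Pi(\rho)$, and hence $V_{ee}(\psi)\ge C(\rho)$.
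\end{proof}

\begin{proof}[Proof of Corollary \ref{finiteN}]
For one particle the transport cost vanishes, so $D(\rho)\le\Lambda_1\int\rho^{4/3}$ for every probability density $\rho\in L^{4/3}(\R^3)$. By homogeneity, $D(n)\le\Lambda_1N^{2/3}\int n^{4/3}$. The first claim follows from Theorem \ref{strong} with $\eta=(1-\delta)n$.

For the numerical bounds we only use $\Lambda_1\le1.1$. Since $(1-\delta)^{4/3}\le1-\delta$, the choice $\delta=K/(8.8\,N^{2/3})$ gives
\[
 \Lambda_N\le K-\frac{K^2}{17.6}\,N^{-2/3}\le K-0.11\,N^{-2/3}.
\]
For $N=2$, the choice $\delta=0.13$ gives $\Lambda_2\le1.206+0.119<1.33$.
\end{proof}

\end{document}
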